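# Rationality of Unitary Coset Conformal Field Theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every completely rational subnet of a conformal net is cofinite, and that the vertex operator algebra of a completely rational net is strongly rational. Together with known results, this shows that cosets of strongly rational unitary vertex operator algebras are strongly rational, and that the Kac–Wakimoto formula holds for every completely rational net. In particular, the two conjectures of F. Xu on coset conformal field theories hold for all compact pairs $H\subset G$ at all levels.

## §1. Introduction

The coset construction (cf. [GKO]) produces a chiral conformal field theory from an inclusion of two others. It has long been expected that the coset of two rational theories is rational. For conformal nets, rational means completely rational (cf. [KLM]). For vertex operator algebras (VOAs), it means strongly rational.

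In [X1], Xu attached a net to an inclusion $H\subset G_L$ of compact groups at level $L$. He made two conjectures about the representations $\pi_{i,\alpha}$ which arise in branching from $LG$ to $LH$. Conj. 1 says that they split into finitely many irreducibles, which generate a finite dimensional fusion ring. Conj. 2, the Kac–Wakimoto formula, expresses their statistical dimensions as limits of ratios of characters. His main theorem (Th. 4.3 of [X1]) settles the diagonal cosets of $SU(N)$.

Later work reduced both conjectures to a finite index condition called cofiniteness (cf. [X2], [L]). This condition was verified for several families of type $A$ in [X1], and in [T] and [Gui] for cosets whose VOA was already known to be strongly rational. Strong rationality was known for special families, such as the $ADE$ coset $W$-algebras [ACL] and the parafermions [DR]. McRae [Mc] reduced the general case to $C_2$-cofiniteness. Riesen [Ri] recently settled the analogous problem for finite group orbifolds.

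It is also now known that every conformal net comes from a unitary VOA (cf. [HT]), and that a strongly rational unitary VOA has a completely rational net (cf. [OAI]). The converse of the last statement is a well known conjecture (cf. [K]). As far as we know, this converse and cofiniteness in general were both open. We prove both.

In §2 we show that a completely rational subnet $\mathcal B$ is always cofinite, with the sharp index bound $\mu_{\mathcal B}$ (Th. 2.1). The proof writes the conditional expectation as an average over Verlinde loops, in the spirit of the hypergroup actions of [Bi].

Sections 3 and 4 prove that a completely rational net has a $C_2$-cofinite VOA (Th. 4.6). A vector of large weight orthogonal to $C_2(V)$ defines a functional on local operators (Prop. 3.3). By the maximum principle, this functional loses a large factor on operators whose support has a gap. But finiteness of the $\mu$-index lets us cut a gap in a product of twist lines at bounded cost. The twist lines come from the permutation solitons of [LX].

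Section 5 deduces rationality from a positivity property of torus traces (Th. 5.3). Section 6 gives the equivalence of the two notions of rationality and the general coset theorem (Th. 6.1), and then Xu's conjectures (Th. 6.2).

Th. 2.1 and Th. 4.6 use only published results. Th. 5.3 uses the preprints [GZ] and [WY], and §6 uses [OAI]. Unitarity is essential throughout, and the coset problem for non-unitary VOAs is not settled here.

## §2. Cofiniteness

### 2.1 Nets and vertex operator algebras

A conformal net $\mathcal A$ is an irreducible, diffeomorphism covariant local net on a separable Hilbert space $\mathcal H$. Its vacuum vector is $\Omega$ and its vacuum state is $\omega$. We freely use Haag duality and the Reeh–Schlieder and Bisognano–Wichmann theorems (cf. 2.1 of [X1]). Inner products are antilinear in the first variable.

Let $I_1,\dots,I_4$ be the consecutive intervals obtained by removing four points from the circle. The net is *completely rational* if it is split and strongly additive, and the inclusion
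$$\mathcal A(I_2)\vee\mathcal A(I_4)\subset(\mathcal A(I_1)\vee\mathcal A(I_3))'$$
has finite index $\mu_{\mathcal A}$. Its conditional expectation $\varepsilon$ then satisfies $\varepsilon(x)\ge\mu_{\mathcal A}^{-1}x$ for $x\ge0$ (cf. [PP]).

All VOAs are simple and unitary, with PCT operator $\Theta$. Let $C_2(V)$ be the span of the vectors $a_{(-2)}b$. It contains $a_{(-k)}b$ for all $k\ge2$. Such a VOA is *strongly rational* if it is rational and $\dim V/C_2(V)<\infty$.

We shall use the following results.

**(A)** ([KLM], [L]) A completely rational net has finitely many irreducible sectors, all of finite index. Every representation on a separable space is a direct sum of them, and only the vacuum sector has trivial monodromy with all sectors. Complete rationality passes in both directions along inclusions of finite index. A tensor product is completely rational if and only if both factors are.

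**(B)** ([CKLW]) A strongly local VOA $V$ satisfies polynomial energy bounds, and its smeared fields generate a conformal net $\mathcal A_V$. The modular conjugation of the upper half circle is $\Theta$. The construction respects tensor products, unitary subalgebras and commutants. By [HT], every conformal net is of the form $\mathcal A_V$.

**(C)** ([OAI]) If $V$ is strongly rational, then it is strongly local, $\mathcal A_V$ is completely rational, and all simple $V$-modules are unitarizable. Hilbert space completion is a braided unitary tensor equivalence from $V$-modules onto the finite index representations of $\mathcal A_V$.

### 2.2 Completely rational subnets are cofinite

**Theorem 2.1.** *Let $\mathcal B$ be a completely rational subnet of a conformal net $\mathcal A$, and put $\mathcal C(I)=\mathcal B(I)'\cap\mathcal A(I)$. Then:*

1. *$\mathcal B(I)\vee\mathcal C(I)\cong\mathcal B(I)\otimes\mathcal C(I)$, and this algebra generates from $\Omega$ the whole isotypic component of the vacuum representation of $\mathcal B$;*
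2. *$[\mathcal A(I):\mathcal B(I)\vee\mathcal C(I)]\le\mu_{\mathcal B}$;*
3. *$\mathcal C$ is completely rational if and only if $\mathcal A$ is.*

*Proof.* Put $\mu=\mu_{\mathcal B}$. Let $R\subset\hat R$ be the two-interval inclusion of $\mathcal B$, with $R=\mathcal B(I_2)\vee\mathcal B(I_4)$. Choose a finite Pimsner–Popa basis $m_1=1,m_2,\dots$, so that
$$s=\sum_i m_i\,\varepsilon(m_i^*s)\quad(s\in\hat R),\qquad\sum_i m_im_i^*=\mu .$$

Let $\pi$ be the representation of $\mathcal B$ on $\mathcal H$. By Haag duality $\hat R$ lies in both $\mathcal B(I_3')$ and $\mathcal B(I_1')$. This gives two representations $\pi^+=\pi_{I_3'}$ and $\pi^-=\pi_{I_1'}$ of $\hat R$, which agree on $R$. Define
$$e=\mu^{-1}\sum_i\pi^+(m_i)\pi^-(m_i)^* .$$
Expanding $sm_i$ in the basis gives $\pi^+(s)e=e\pi^-(s)$ for $s\in\hat R$. In particular $e$ commutes with $\pi(\mathcal B(I_2))$ and $\pi(\mathcal B(I_4))$. Both $\pi^\pm(\hat R)$ commute with $\pi(\mathcal B(I_1))$ and $\pi(\mathcal B(I_3))$. By strong additivity, $e$ is therefore central in $\pi(\mathcal B)''$.

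On a vacuum summand $e=1$. Suppose that $e\ne0$ on an irreducible summand $\alpha$. Then $\pi^+=\pi^-$ there. Localize $\alpha$ in $I_1$, and let $u\in\hat R$ transport an arbitrary sector $\lambda$ from $I_4$ to $I_2$. We get $\alpha(u)=u$, which says that $\alpha$ and $\lambda$ have trivial monodromy. By (A), $\alpha$ is the vacuum. Thus $e$ is the projection onto the vacuum isotypic component $\mathcal H_{\mathcal B}\otimes K$.

For $x\in\mathcal A(I_1)$ put
$$F(x)=\mu^{-1}\sum_i\pi^+(m_i)\,x\,\pi^+(m_i)^*\in\mathcal A(I_3').$$
We have $\pi^+=\pi^-$ on $e\mathcal H$, and $x$ commutes with $\pi^-(\hat R)$. Hence $F(x)e=exe$. Taking adjoints shows that $F(x)$ commutes with $e$.

Ad (1): Put $Q(I)=\mathcal A(I)\cap\{e\}'$. It contains $\mathcal C(I)$, by strong additivity. By Haag duality,
$$\mathcal B(I)\otimes1\subset Q(I)e\subset\mathcal B(I)\otimes B(K).$$
The splitting theorem of [GK] shows that $Q(I)e$ is the tensor product of $\mathcal B(I)$ and its relative commutant. The map $y\mapsto ye$ is faithful on $Q(I)$, so $Q(I)=\mathcal B(I)\vee\mathcal C(I)\cong\mathcal B(I)\otimes\mathcal C(I)$. Finally $ex\Omega=F(x)\Omega$, so Reeh–Schlieder gives $\overline{Q(I)\Omega}=e\mathcal H$.

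Ad (2): The vacuum preserving expectation of $\mathcal A(I_1)$ onto $Q(I_1)$ sends $x\Omega$ to $ex\Omega$. Since $\Omega$ is separating for $\mathcal A(I_3')$, this expectation equals $F$. The term $m_1=1$ gives $F(x)\ge\mu^{-1}x$ for $x\ge0$.

Ad (3): Apply (A) to $\mathcal B\otimes\mathcal C\subset\mathcal A$. ∎

The bound is attained by $SU(2)_1\subset(E_8)_1$, where both sides equal $2$.

## §3. Fields at infinity

### 3.1 Analytic continuation in the end points

From now on $\mathcal A=\mathcal A_V$ with $V\neq\mathbb C$ strongly local. Identify the circle with $\mathbb R\cup\{\infty\}$ so that $(-1,1)$ is the upper half circle. An operator is *local* if it lies in $\mathcal A(I)$ for a bounded interval $I$.

We write $x(b)$ for the translate of $x$ by $b$, and $U_z$ for the dilation by $z$. The open upper half plane is $\mathbb C_+$. Let $\Delta_I$ be the modular operator of $\mathcal A(I)$, and put $\Delta=\Delta_{(-1,1)}$. By [BDL],
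$$\Delta^{1/4}U_z\xi=z^{L_0}\Delta^{1/4}\xi\qquad(0<z\le1,\ \xi\in\operatorname{Dom}\Delta^{1/2}).\tag{3.1}$$

A quasi-primary vector $u$ of weight $n_u$ gives a field $u(t)$. The vector $u(t)\Omega$ extends holomorphically to $\mathbb C_+$, with norm a constant times $(\operatorname{Im}t)^{-n_u}$. We let $u,v$ run over a basis of quasi-primary vectors with hermitian fields.

Let $J$ be the modular conjugation of $\mathcal A((0,\infty))$, and let $a\in\mathcal A((-1,1))$. For $w_1<w_2$, let $a[w_1,w_2]$ be the image of $a$ under the increasing affine map of $(-1,1)$ onto $(w_1,w_2)$. Put
$$a[w_2,w_1]=(Ja^*J)[w_1,w_2],\qquad a[w,w]=\omega(a)1 .$$
The dilations converge weakly to the projection onto $\Omega$ as $z\to0$. Hence $a[w_1,w_2]$ is weakly continuous on $\mathbb R^2$.

**Lemma 3.1.** *The function $a[w_1,w_2]\Omega$ is the boundary value of a bounded holomorphic function on $\mathbb C_+^2$.*

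*Proof.* Fix $w_1$. Varying $w_2$ dilates about $w_1$ an operator localized to the right of $w_1$. By Bisognano–Wichmann the vector extends boundedly to $w_2\in\mathbb C_+$. The identity $\Delta_{(0,\infty)}^{1/2}y\Omega=Jy^*\Omega$ gives the stated boundary values for $w_2<w_1$. The same argument applies to $w_1$. Hence the double Poisson integral is holomorphic. ∎

Part (1) of the next lemma is a form of the short distance expansion of [FJ].

**Lemma 3.2.** *(1) Let $I$ be a bounded interval with midpoint $t_0$. For $\zeta\in\operatorname{Dom}\Delta_I^{-1/2}$ put $\|\zeta\|_I=\|\zeta\|+\|\Delta_I^{-1/2}\zeta\|$. Then $G_u(t)=\langle\zeta,u(t)\Omega\rangle$ is holomorphic and $O(\|\zeta\|_I)$ on a fixed neighbourhood of $t_0$. For $a\in\mathcal A((-1,1))$ there are constants $c_{u,j}$, independent of $\zeta$, such that for every $k$, as $z\downarrow0$,*
$$\langle\zeta,a[t_0-z,t_0+z]\Omega\rangle=\sum_{n_u+j<k}c_{u,j}\,z^{n_u+j}G_u^{(j)}(t_0)+O(z^k\|\zeta\|_I).$$

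*(2) Let $G_z$, for small $z>0$, be uniformly bounded holomorphic functions on a disc about $0$. Suppose $\int gG_z=O(z^s)$ for every test function $g$ supported near $0$. Then $G_z^{(j)}(0)=O(z^{s-1/4})$ for every $j$.*

*Proof.* Ad (1): We may assume $I=(-1,1)$. Let $S$ be the Tomita operator of $\mathcal A(I')$. The function $\langle u(\bar t)\Omega,S\zeta\rangle$ continues $G_u$ across $I$ to the lower half plane. Both pieces are $O(\|\zeta\|_I|\operatorname{Im}t|^{-n_u})$. The bound near $0$ follows by applying the maximum principle to $(t^2-\frac14)^{n_u}G_u(t)$ on $|t|\le\frac12$.

By (3.1),
$$\langle\zeta,U_z\xi\rangle=\sum_m z^m\langle\Delta^{-1/4}\zeta,P_m\Delta^{1/4}\xi\rangle,$$
where $P_m$ projects onto $V_m$. Take $\xi=u(g)\Omega$ with $g$ supported in $I$. The $m$-th coefficient is then a fixed multiple of $G_u^{(m-n_u)}(0)$, and is zero if $n_u>m$. These $\xi$ span a core for $\Delta^{1/4}$, so the vectors $P_m\Delta^{1/4}\xi$ span $V_m$. Now take $\xi=a\Omega$.

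Ad (2): By Banach–Steinhaus, $|\int gG_z|\le C\|g\|_{C^M}z^s$ for some $M$. Choose $g$ with integral $1$ and with vanishing moments of orders $1,\dots,k-1$. Testing against the $j$-th derivative of $\rho^{-1}g(\cdot/\rho)$ gives
$$|G_z^{(j)}(0)|\le C(\rho^k+\rho^{-M-j-1}z^s).$$
Take $\rho=z^{1/(4(M+j+1))}$ and $k$ large. ∎

### 3.2 The functional of a vector orthogonal to $C_2(V)$

Suppose $V_n\not\subset C_2(V)$, with $n\ge1$. Since $\Theta$ preserves $C_2(V)$, there is a nonzero $\phi\in V_n$ orthogonal to $C_2(V)$ with $(-1)^n\Theta\phi=\phi$. Since $L_{-1}V\subset C_2(V)$, the vector $\phi$ is quasi-primary, and its field is hermitian.

**Proposition 3.3.** *The formula $\Phi(x)=\lim_{t\to\infty}t^{2n}\omega(\phi(t)x)$ defines a nonzero hermitian functional on local operators, with the following properties.*

1. *It is normal on each bounded interval and translation invariant. Dilation by $z$ multiplies it by $z^n$.*
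2. *For local $x$, the function $\Phi(x\,a[w_1,w_2])$ extends continuously to $\overline{\mathbb C}{}_+^2$. The extension is holomorphic inside, has polynomial growth, and equals $\omega(a)\Phi(x)$ on the diagonal.*
3. *Let $x\in\mathcal A(I)$ and $y\in\mathcal A(\tilde I)$ be local. Then $\Phi(x\,y(b))$ extends to a bounded holomorphic function of $b$ outside the segment $\overline{I-\tilde I}$. Its boundary values are $\Phi(x\,y(b))$ from above and $\Phi(y(b)\,x)$ from below.*

*Proof.* Ad (1): For $x\in\mathcal A((-r,r))$ define
$$F_x(w)=\langle x^*\Omega,\phi(w)\Omega\rangle\ \ (\operatorname{Im}w>0),\qquad F_x(w)=\langle\phi(\bar w)\Omega,x\Omega\rangle\ \ (\operatorname{Im}w<0).$$
By locality these join to a holomorphic function off $[-r,r]$. By Möbius covariance $w^{2n}F_x(w)$ is holomorphic at $\infty$, and $\Phi(x)$ is its value there.

On $|w|=2r$ we have $|w^2-4r^2|=4r|\operatorname{Im}w|$. The maximum principle gives
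$$|(w^2-4r^2)^nF_x(w)|\le C(4r)^n\max(\|x\Omega\|,\|x^*\Omega\|)\qquad(|w|\ge2r).\tag{3.2}$$
Hence $\Phi$ is normal on bounded intervals. Hermiticity and covariance follow from the definition. If $\Phi$ were zero, Möbius covariance would make every $F_x$ vanish on the real points off $[-r,r]$. This contradicts Reeh–Schlieder.

Ad (2): The vector functionals $\Phi_s(x)=(-is)^{2n}\langle\phi(is)\Omega,x\Omega\rangle$ converge to $\Phi$ as $s\to\infty$. On $\mathcal A((-r,r))$ their norms are at most $C(4r)^n$. This follows from (3.2) for $s\ge2r$, and directly for $s\le2r$. By Lemma 3.1 the functions
$$(w_1+i)^{-n}(w_2+i)^{-n}\,\Phi_s(x\,a[w_1,w_2])$$
are holomorphic on $\mathbb C_+^2$ and bounded uniformly in $s$. Their boundary values converge pointwise to a continuous function, so we may pass to the limit in the Poisson formula. On the diagonal the boundary values are constant.

Ad (3): By hermiticity, (2) holds for $\Phi(a[w_1,w_2]\,x)$ in the lower half planes. By locality the two extensions of $\Phi(x\,y(b))$ join outside the segment. The resulting function has at most a pole at $\infty$, so it suffices to show that it is $O(b^{1/2})$ as $b\to+\infty$.

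We may assume $x,y\in\mathcal A((-1,1))$. Put $x_z=x[-z,z]$ and $y_z=y[1-z,1+z]$. By (1), we must prove that $\Phi(x_zy_z)=O(z^{n-1/2})$.

The three point function of $\phi,u,v$ is a multiple of $\langle\phi,u_{(n_u+n_v-n-1)}v\rangle$. It therefore vanishes when $n_u+n_v<n$. Let $f$ be a real test function supported near $\infty$, and $g$ one supported near $1$. Apply Lemma 3.2(1) at $t_0=0$ to $\zeta=u(g)\phi(f)\Omega$. For $n_u<n$ we get
$$\omega(\phi(f)\,x_z\,u(g))=O(z^{n-n_u}).$$

Now put $\zeta_z=x_z^*\phi(f)\Omega$. The norms $\|\zeta_z\|_{(2/3,4/3)}$ are bounded as $z\to0$. By Lemma 3.2(2), each derivative of $\langle\zeta_z,u(t)\Omega\rangle$ at $t=1$ is $O(z^{n-n_u-1/4})$. Lemma 3.2(1) at $t_0=1$ then gives
$$\omega(\phi(f)\,x_zy_z)=O(z^{n-1/4}).$$
Finally apply Lemma 3.2(2) to $w^{2n}F_{x_zy_z}(w)$ in the variable $1/w$. These functions are uniformly bounded by (3.2). ∎

## §4. Cutting twist lines

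In this section $\mathcal A=\mathcal A_V$ is completely rational and $\mu=\mu_{\mathcal A}$.

### 4.1 Ends and lines

Let $\mathcal F$ be $\mathcal A^{\otimes2}$ or $\mathcal A^{\otimes3}$, and let $\sigma$ be a transposition of two factors. We recall the $\sigma$-twisted representation $\pi$ (cf. [LX]).

The line $\mathbb R$ has two lifts to the double cover of the circle, which is again a circle. By diffeomorphism covariance each lift gives a representation of the local algebras of $\mathcal A$ on $\mathcal H$. By the split property the two combine to a locally normal representation of the two exchanged factors. A third factor, if present, acts in its vacuum representation.

For a bounded interval $Z$, let $\mathcal N(Z)$ be the commutant of the operators $\pi(x)$ with $x$ local outside $Z$. Then $\pi(\mathcal F(Z))\subset\mathcal N(Z)$ is a two-interval inclusion of $\mathcal A$, tensored with $\mathcal A(Z)$ if there is a third factor. It has index $\mu$.

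An *end* in $Z$ is a bounded operator $E$ from the vacuum space of $\mathcal F$ to the space of $\pi$ such that, for local $x$,
$$Ex=\pi(x)E\quad(x\text{ to the left of }Z),\qquad E\sigma(x)=\pi(x)E\quad(x\text{ to the right of }Z).$$
Ends have the following properties.

- Unitary ends exist. Indeed, the two lifts of $Z'$ define a normal representation of the type III factor $\mathcal F(Z')$, and it is unitarily equivalent to the defining one.
- If $E$ is an end in $Z$, then so is $rEx$ for $r\in\mathcal N(Z)$ and $x\in\mathcal F(Z)$.
- Increasing affine maps lift to the double cover. They therefore act on the algebras $\mathcal N(Z)$ and, up to phases, on ends.
- Let $E_1,E_2$ be ends in $Z_1,Z_2$, and let $I$ be the smallest interval containing $Z_1\cup Z_2$. Then $E_2E_1^*\in\mathcal N(I)$. By strong additivity and Haag duality, $E_2^*E_1\in\mathcal F(I)$. Moreover $E_2^*E_1x=\sigma(x)E_2^*E_1$ for $x$ localized between $Z_1$ and $Z_2$.

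If $\|E_1\|,\|E_2\|\le1$, we call $E_2^*E_1$ a *line* with *zones* $Z_1,Z_2$. Its *span* is the interval between the zones, and is empty if they overlap.

The next lemma is the only place where finiteness of $\mu$ enters. Put $Z=(-1,1)$, $Z_-=(-1,-\frac13)$, $Z_0=(-\frac13,\frac13)$ and $Z_+=(\frac13,1)$.

**Lemma 4.1.** *Let $\eta>0$. There are finitely many scalars $c_i$, ends $E^i_\pm$ in $Z_\pm$ of norm at most $1$, and a positive $p\in\mathcal F(Z)$ with $\omega(p)\le\eta$, such that*
$$r=1-\sum_i c_iE^i_+E^{i*}_-\quad\text{satisfies}\quad r^*r\le\mu\,\pi(p).$$
*The same holds with $+$ and $-$ exchanged.*

*Proof.* For $r\in\mathcal N(Z)$ write $\varepsilon(r^*r)=\pi(p)$, and set $\|r\|_2^2=\omega(p)$. Since $r^*r\le\mu\pi(p)$, it suffices to approximate $1$ in $\|\cdot\|_2$.

Choose unitary ends $E_\pm$ in $Z_\pm$. By strong additivity, $E_+^*E_-\in\mathcal F(Z)$ is a bounded strong limit of sums of products $x_+x_-x_0$, with $x_j\in\mathcal F(Z_j)$. Hence $1$ is a $\|\cdot\|_2$-limit of sums of operators
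$$E_+x_+x_-x_0E_-^*=E_+x_+x_-E_-^*\,\pi(\sigma(x_0)).$$
We have $\|r\pi(y)\|_2\le\|r\|\,\|y\Omega\|$. By Reeh–Schlieder we may therefore replace $\sigma(x_0)$ by some $y\in\mathcal F(Z_-)$, with arbitrarily small error. The resulting operator is $(E_+x_+)(\pi(y^*)E_-x_-^*)^*$, which has the required form. The exchanged statement is proved in the same way. ∎

### 4.2 Words

Let $\phi\in V_n$ be as in 3.2, scaled so that $\Phi$ has norm $1$ on $\mathcal A((0,1))$. Put
$$\mathcal F=\mathcal A^{\otimes3},\qquad\Psi=\Phi\otimes\Phi\otimes\omega,\qquad N=2n.$$
The vector $\phi\otimes\phi\otimes\Omega$ is orthogonal to $C_2(V^{\otimes3})$, and $\Psi$ is its functional. So Prop. 3.3 applies to $\Psi$ with weight $N$, and $\Psi$ has norm $|I|^N$ on $\mathcal F(I)$. All constants below, including the meaning of "$N$ large", are independent of $\phi$.

A *letter* is either a line, for any transposition, or a contraction in $\mathcal F(Z)$ for a bounded interval $Z$, called its zone. A *word* $X$ is a finite sequence of letters whose lines have spans of total length at most $4$. We also write $X$ for the product of the letters.

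The *hull* of $X$ is the smallest interval containing all its zones. Let $D(X)$ be the length of the hull, and let $m(X)$ be the number of zones, counted with multiplicity. A subinterval of the hull is *free* if it meets no zone. A line *crosses* a free interval if its span contains that interval.

For a constant $\kappa\ge3$, to be fixed shortly, define
$$\operatorname{cost}(X)=m(X)+N\Big(\kappa\sum_{\text{zones}}|Z|^{3/4}+2D(X)^{3/4}\Big),$$
$$\Sigma=\sup_X\big(\log|\Psi(X)|-\operatorname{cost}(X)\big),\qquad M(X)=e^{\Sigma+\operatorname{cost}(X)}.$$
Since $|\Psi(X)|\le D(X)^N$, we have $\Sigma\le0$. By definition $|\Psi(X)|\le M(X)$ for every word. Call $X$ *$\theta$-good* if $|\Psi(X)|\ge\theta M(X)$.

**Lemma 4.2.** *There is an absolute constant $K$ such that, for each $\kappa$, we have $\Sigma\ge-KN$ for large $N$.*

*Proof.* Put $\delta=\kappa^{-4/3}$. Choose a line $W$ of $\mathcal A^{\otimes2}$ with zones $(-1,-1+\delta)$ and $(1-\delta,1)$. By Reeh–Schlieder we can modify one end so that $\omega(W)\ne0$. Put
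$$y=(\Phi\otimes\mathrm{id})(W),\qquad d=(\mathrm{id}\otimes\omega)(W).$$
For $x\in\mathcal A((-\frac12,\frac12))$, the intertwining property of $W$ gives $\omega(xy)=\Phi(dx)$ and $\omega(yx)=\Phi(xd)$. Let $A$ be the supremum of $|\Phi(dx)|$ and $|\Phi(xd)|$ over contractions $x$ in this algebra. Since $\Phi$ is hermitian,
$$\Psi(W_{13}^*W_{23})=\|y\Omega\|^2,\qquad\Psi(W_{13}W_{23}^*)=\|y^*\Omega\|^2.$$
So one of these two words has value at least $A^2$. Each has cost at most $4+8N$.

To bound $A$ from below, choose a contraction $a\in\mathcal A((-1,1))$ with $|\Phi(a[1,2])|\ge\frac12$. By Prop. 3.3(2), hermiticity and locality, $h(\lambda)=\Phi(d\,a[\lambda,2\lambda])$ extends holomorphically to $\mathbb C\setminus[-1,1]$ with polynomial growth. As $\lambda\to+\infty$,
$$\lambda^{-n}h(\lambda)=\Phi\big(d[-1/\lambda,1/\lambda]\,a[1,2]\big)\to\omega(W)\,\Phi(a[1,2]).$$
On both sides of the slit $|h|\le3^n$, and $|h|\le A$ on $[-\frac14,\frac14]$. The latter segment has harmonic measure $\vartheta=\frac2\pi\arcsin\frac14$ seen from $\infty$. Apply the maximum principle to $\log|h(\lambda)|-n\log|\lambda+\sqrt{\lambda^2-1}|$. It gives
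$$\vartheta\log A\ge\log|\omega(W)/2|-n\log6 .$$
As $W$ is independent of $N$, the lemma follows. ∎

Put $D_0=e^{-K-1}$, and fix $\kappa$ so large that $((K+1)/\kappa)^{4/3}\le D_0/12$.

**Lemma 4.3.** *There are constants $c>0$ and $k_0$ with the following property. For large $N$, every $\frac12$-good word has $D(X)\ge D_0$, and the middle third of its hull contains a free interval of length at least $c/N$ crossed by at most $k_0$ lines.*

*Proof.* Write $D=D(X)$. Lemma 4.2 and $|\Psi(X)|\le D^N$ give
$$(2D^{3/4}-\log D)+m(X)/N+\kappa\sum|Z|^{3/4}\le K+1 .$$
All three terms are nonnegative. Hence $D\ge D_0$, $m(X)\le(K+1)N$ and $\sum|Z|\le D_0/12$.

The points lying in more than $k_0=48/D_0$ spans have measure at most $D_0/12$. Remove these points and the zones from the middle third. What remains has measure at least $D_0/6$ and consists of at most $m(X)+1$ intervals. ∎

### 4.3 Cutting a line

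We first show that $\Psi$ behaves like the vacuum at short distances.

**Lemma 4.4.** *For each $\eta>0$ there is a compactly supported probability measure $\nu$ on $\mathbb R$ with the following property. Let $N$ be large, let $0<\ell\le N^{-3/2}$, and let $X$ be a word whose hull contains $0$. For $a\in\mathcal F((-1,1))$ put $\bar a=\int a[\ell(t-1),\ell(t+1)]\,d\nu(t)$. Then*
$$|\Psi(X\bar a)-\omega(a)\Psi(X)|\le\eta\|a\|M(X).$$

*Proof.* Assume $\|a\|=1$. Appending the letter $a[w_1,w_2]$ to $X$ raises the cost by at most $1+(\kappa+2)N(|w_1|^{3/4}+|w_2|^{3/4})$. Define
$$\chi(w)=\exp\Big(-\frac{(\kappa+2)N}{\cos(3\pi/8)}(-iw)^{3/4}\Big),\qquad g(w_1,w_2)=\chi(w_1)\chi(w_2)\,\Psi(X\,a[w_1,w_2]).$$
By Prop. 3.3(2), $g$ is bounded and holomorphic on $\mathbb C_+^2$. On $\mathbb R^2$, and hence everywhere, $|g|\le3M(X)$.

Let $P_s$ be the Poisson kernel at height $s\ge2$. Poisson's formula and Cauchy's estimate give
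$$\int P_s(t)\,g(\ell(t-1),\ell(t+1))\,dt=g(\ell(is-1),\ell(is+1))=\chi(i\ell s)^2\omega(a)\Psi(X)+O(M(X)/s),$$
with an absolute implied constant. Choose $s$ large. Then let $\nu$ be the normalized restriction of $P_s(t)dt$ to a sufficiently large interval. Since $N\ell^{3/4}\le N^{-1/8}$, we have $\chi(\ell w)\to1$ locally uniformly as $N\to\infty$. This proves the estimate. ∎

**Lemma 4.5.** *For each $\theta>0$ there are $\theta'>0$ and $T\ge1$ such that the following holds for large $N$ and $0<\ell\le N^{-3/2}$. Let $X$ be $\theta$-good, with a free interval $\Gamma$ of length at least $T\ell$ crossed by $k\ge1$ lines. Then some $\theta'$-good word with the same hull has a free interval in $\Gamma$, of length $2\ell/3$, crossed by $k-1$ lines.*

*Proof.* Translate so that $\Gamma$ is centred at $0$. Let $E_2^*E_1$ be a line crossing $\Gamma$. We assume that $E_1$ is its left end, the other case being symmetric.

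Choose $\eta$ with $31\sqrt{\mu\eta}\le\theta/2$, and take $r,p,c_i,E_\pm^i$ from Lemma 4.1. Let $\nu$ be given by Lemma 4.4 with accuracy $\eta/(1+\|p\|)$. Choose $T$ so that $\ell(t+Z)\subset\tilde Z:=(-T\ell/2,T\ell/2)$ for all $t\in\operatorname{supp}\nu$. A subscript $t$ will denote transport by the affine map $w\mapsto\ell(t+w)$, and a bar will denote the average over $\nu$.

For $r'\in\mathcal N(\tilde Z)$, let $X[r']$ be the product obtained from $X$ by replacing $E_2^*E_1$ with $E_2^*r'E_1$. If $E$ is a unitary end in $\tilde Z$, then
$$E_2^*r'E_1=(E_2^*r'E)(E^*E_1).$$
So for $\|r'\|\le1$ and large $N$, $X[r']$ is a word of cost at most $\operatorname{cost}(X)+3$.

The products $X_{i,t}=X[(E_+^iE_-^{i*})_t]$ are also words of cost at most $\operatorname{cost}(X)+3$, with new zones $\ell(t+Z_\pm)$. In $X_{i,t}$ the interval $\ell(t+Z_0)$ is free and is crossed by $k-1$ lines. By Lemma 4.1,
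$$\Psi(X)=\sum_i c_i\int\Psi(X_{i,t})\,d\nu(t)+\Psi(X[\bar r]).\tag{4.1}$$

We estimate the last term. By operator convexity, $\bar r^*\bar r\le\mu\pi(\bar p)$. Write $\bar r=r_1+r_2\pi(\bar p)$, where $r_2=\bar r(\pi(\bar p)+\eta)^{-1}$ and $r_1=\eta r_2$. Then
$$\|r_1\|\le\tfrac12\sqrt{\mu\eta},\qquad\|r_2\|\le\tfrac12\sqrt{\mu/\eta}.$$
The operator $\bar p$ is localized in $\Gamma$. It therefore passes through $E_1$ and all later letters of $X$, at the price of a permutation $\gamma$ of the tensor factors:
$$X[r_2\pi(\bar p)]=X[r_2]\,\overline{\gamma(p)}.$$
Since $\omega(\gamma(p))\le\eta$, Lemma 4.4 gives
$$|\Psi(X[\bar r])|\le e^3M(X)\big(\|r_1\|+2\eta\|r_2\|\big)\le31\sqrt{\mu\eta}\,M(X)\le\tfrac\theta2M(X).$$
By (4.1), some $X_{i,t}$ is $\theta'$-good with $\theta'=\theta/(3e^3\sum|c_i|)$. ∎

### 4.4 $C_2$-cofiniteness

**Theorem 4.6.** *If $\mathcal A_V$ is completely rational, then $V$ is $C_2$-cofinite.*

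*Proof.* If not, the constructions above apply for arbitrarily large $N$. Start from a $\frac12$-good word and the free interval given by Lemma 4.3. Apply Lemma 4.5 at most $k_0$ times. Use $\ell=N^{-3/2}$ first, and afterwards a fixed fraction of the preceding $\ell$.

We obtain constants $\theta,c>0$ independent of $N$, and a $\theta$-good word $X$ with $D=D(X)\ge D_0$. The middle third of its hull contains a free interval, of length $g\ge cN^{-3/2}$, which no line crosses. Every letter lies on one side of this interval. By locality $X=X_1X_2$, where $X_1$ consists of the letters on the left and $X_2$ of those on the right.

By Prop. 3.3(3), $f(b)=\Psi(X_1X_2(b))$ is bounded and holomorphic on the Riemann sphere slit along $[-D,-g]$. Its boundary values are the values of $\Psi$ on the words $X_1X_2(b)$ and $X_2(b)X_1$. These have the same zone lengths and span lengths as $X$. Their hulls have length at most
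$$\max(2D/3,\ D+b,\ -b-g).$$
Hence $|f|\le M(X)$ on the whole slit. On $[-2D/3,-D/3]$ we have the better bound
$$|f|\le M(X)\exp\big(-2N(1-(2/3)^{3/4})D^{3/4}\big).$$

The harmonic measure of the slit, seen from $0$, has density
$$\frac{\sqrt{Dg}}{\pi|b|\sqrt{(b+D)(-g-b)}}\ \ge\ \frac{2\sqrt{Dg}}{\pi D^2}.$$
Since $\log|f|$ is subharmonic, there are constants $c',c''>0$ independent of $N$ with
$$\log\theta\le\log\frac{|f(0)|}{M(X)}\le-c'N\sqrt g\,D^{1/4}\le-c''N^{1/4}.$$
This is impossible for large $N$. ∎

## §5. Positivity on the torus

In this section $V$ is strongly local and $C_2$-cofinite, and $\mathcal A_V$ is split.

### 5.1 Trace functions

We use the notation of [Z]. Thus $o(v)$ is the zero mode of $v$, and $Y[a,u]=Y(e^{uL_0}a,e^u-1)$ is the cylinder vertex operator, with grading $L[0]$. With $q=e^{2\pi i\tau}$, put
$$F_W(v,\tau)=\operatorname{Tr}_W o(v)q^{L_0-c/24},\qquad\hat F(v,\tau)=F_V(\tau^{-L[0]}v,-1/\tau).$$
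We need three known results.

**(D)** ([Z]) The two point function
$$Z(a,b;u,\tau)=\operatorname{Tr}_V Y(e^{uL_0}a,e^u)Y(b,1)q^{L_0-c/24}$$
converges for $0<\operatorname{Re}u<2\pi\operatorname{Im}\tau$. It extends to an elliptic function of $u$ with poles only on the period lattice $2\pi i(\mathbb Z+\tau\mathbb Z)$. Its Laurent series at $0$ is $F_V(Y[a,u]b,\tau)$.

**(E)** ([Mi], [GZ]; see also [St]) Let $P=\bigoplus_hP_{[h]}$ be a projective generator of the category of grading-restricted generalized $V$-modules. Its weights $h$ are rational. There are pseudo-traces $t_h$ such that
$$\hat F(v,\tau)=\sum_h t_h\big(o(v)q^{L_0-c/24}\big).$$
They are defined on the operators on $P_{[h]}$ commuting with $\operatorname{End}_V(P)$, and satisfy $t_h(xy)=t_{h'}(yx)$ for such operators between $P_{[h]}$ and $P_{[h']}$. The statements in (D) also hold for pseudo-traces.

**(F)** ([WY]) Suppose $V$ is simple and $C_2$-cofinite, and $\hat F=\sum_Ws_WF_W$ as a function of $(v,\tau)$, with constants $s_W$ and simple modules $W$. Then $V$ is rational.

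Let $\mathcal M$ be the algebra of the upper half circle.

**Lemma 5.1.** *For $x\in\mathcal M$ and $0<q<1$ we have $\operatorname{Tr}(q^{L_0}x\Theta x\Theta)\ge0$.*

*Proof.* Put $T=q^{L_0}x\Theta x\Theta$. For each $d$, the operator $T\otimes1$ preserves the natural cone of $\mathcal M\otimes M_d(\mathbb C)$. For $x\Theta x\Theta$ this is standard. For $q^{L_0}$ it follows from (3.1), because dilation by $q$ is an endomorphism of $\mathcal M$.

By the split property and [Haa], $\mathcal M$ is an infinite tensor product of matrix algebras. Splitting off finitely many factors writes the standard form as $\mathcal H=L^2(M_d(\mathbb C))\otimes\mathcal H^{(d)}$. There are unit vectors $\xi^{(d)}$ in the natural cones of $\mathcal H^{(d)}$ such that the projections $e_d$ onto $L^2(M_d(\mathbb C))\otimes\xi^{(d)}$ increase to $1$.

The vector $\Xi=\sum_{i,j}(e_{ij}\otimes\xi^{(d)})\otimes e_{ij}$ lies in the natural cone of $\mathcal M\otimes M_d(\mathbb C)$. Self-duality of the cone gives
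$$\operatorname{Tr}(e_dTe_d)=\langle\Xi,(T\otimes1)\Xi\rangle\ge0 .$$
Since $T$ is trace class, we may let $d\to\infty$. ∎

Put $a^\dagger=(-1)^{L[0]}\Theta a=e^{L_1}(-1)^{L_0}\Theta a$.

**Lemma 5.2.** *For $a\in V$ and $s>0$,*
$$\sum_h t_h\big(o(a)o(a^\dagger)e^{-2\pi sL_0}\big)\ge0 .$$

*Proof.* Put $a'=(is)^{-L[0]}a$. Smear $Y(e^{i\theta L_0}a',e^{i\theta})$ with a test function supported in $(0,\pi)$. The result is a finite sum of operators affiliated with $\mathcal M$. Apply Lemma 5.1 to their bounded spectral truncations. The energy bounds allow us to pass to the limit by dominated convergence. This shows that the kernel
$$k(\theta,\theta')=Z\big(a',\Theta a';\,i(\theta+\bar\theta'),\,i/s\big)$$
is positive semidefinite on $(0,\pi)$.

By (D), $k$ is holomorphic in $\theta$ and antiholomorphic in $\theta'$ on the strip $0<\operatorname{Re}\theta<\pi$. It is therefore positive semidefinite on the whole strip. Indeed, positivity passes to the matrix of Taylor coefficients at a real point, and then along chains of discs.

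Let $\hat Z$ be the two point function formed with the pseudo-traces $t_h$. We have $(is)^{-L[0]}a^\dagger=\Theta a'$. Comparing Laurent series at $u=0$ gives
$$\hat Z(a,a^\dagger;u,is)=Z\big(a',\Theta a';\,u/(is),\,i/s\big).$$
Now integrate $k$ in both variables over the segment $\frac\pi2+i[0,2\pi/s]$. This averages $\hat Z$ over a period of $\operatorname{Im}u$ on the line $\operatorname{Re}u=-\pi s$, or equivalently on $\operatorname{Re}u=\pi s$. The average is a positive multiple of the stated sum. ∎

### 5.2 Rationality

**Theorem 5.3.** *If $V$ is strongly local and $C_2$-cofinite, and $\mathcal A_V$ is split, then $V$ is rational.*

*Proof.* Let $\mathfrak A_h$ be the finite dimensional algebra of operators on $P_{[h]}$ given by degree zero polynomials in the modes. By weak associativity, each such polynomial agrees on $\bigoplus_{h'\le h}P_{[h']}$ with a single zero mode $o(a)$.

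The rule $o(a)\mapsto o(a^\dagger)$ defines an antilinear anti-involution of $\mathfrak A_h$ which fixes $L_0$. To see this, note that $o(a^\dagger)$ acts on the conjugate contragredient of $P$ as the adjoint of $o(a)$, and that this module is a quotient of a multiple of $P$.

Choose a linear map $x\mapsto a(x)$ from $\mathfrak A_h$ to $V$ such that $o(a(x))$ equals $x$ on $P_{[h]}$ and vanishes on $P_{[h']}$ for $h'<h$. This is possible after multiplying by a polynomial in $L_0$. By Lemma 5.2 there is $\delta>0$ such that, as $s\to\infty$,
$$t_h\big(xx^\dagger e^{-2\pi s(L_0-h)}\big)+O(e^{-\delta s}\|x\|^2)\ge0 .$$
The element $L_0-h$ is central and nilpotent in $\mathfrak A_h$. Replace $x$ by $e^{\pi s(L_0-h)}x$, whose norm grows only polynomially in $s$. In the limit we obtain $t_h(xx^\dagger)\ge0$.

If $x$ lies in the radical of $\mathfrak A_h$, then $y=xx^\dagger$ is self-adjoint and nilpotent. The Cauchy–Schwarz inequality $|t_h(y^j)|^2\le t_h(1)t_h(y^{2j})$ gives $t_h(y)=0$, and hence $t_h(x)=0$. So $t_h$ is a trace on the semisimple quotient of $\mathfrak A_h$.

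By the density theorem, the simple $\mathfrak A_h$-modules are the nonzero weight spaces $W_h$ of the simple $V$-modules, and these are pairwise inequivalent. Thus $t_h=\sum_Ws_{W,h}\operatorname{Tr}_{W_h}$ on $\mathfrak A_h$.

Suppose $W_h$ and $W_{h'}$ are nonzero. By density again, there are homogeneous polynomials $x,y$ in the modes such that $xy$ and $yx$ act as rank one idempotents on $W_h$ and $W_{h'}$ respectively, and as zero on the corresponding weight spaces of the other simple modules. Then
$$s_{W,h}=t_h(xy)=t_{h'}(yx)=s_{W,h'}.$$
Hence $\hat F=\sum_Ws_WF_W$, and (F) applies. ∎

## §6. The two conjectures

### 6.1 The main theorems

**Theorem 6.1.**

1. *A conformal net is completely rational if and only if its vertex operator algebra is strongly rational.*
2. *Every finite index representation $\pi$ of a completely rational conformal net satisfies the Kac–Wakimoto formula*
$$d(\pi)=\lim_{\beta\downarrow0}\frac{\operatorname{Tr}_{\mathcal H_\pi}e^{-\beta L_0}}{\operatorname{Tr}_{\mathcal H}e^{-\beta L_0}}.$$
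3. *Let $V$ be a strongly rational unitary VOA and $B\subset V$ a strongly rational unitary subalgebra. Then the commutant of $B$ in $V$ is strongly rational.*

*Proof.* Ad (1): By (B) the net is $\mathcal A_V$ with $V$ strongly local. One direction is Th. 4.6 together with Th. 5.3. The other is (C).

Ad (2): By (1) and (C), $\pi$ is the completion of a unitary $V$-module $W$, and $d(\pi)$ is the Frobenius–Perron dimension of $W$. All simple modules are unitary, so those other than $V$ have positive lowest weight. Under this condition the limit equals the Frobenius–Perron dimension, by [DJX].

Ad (3): By (C), both $\mathcal A_V$ and $\mathcal A_B$ are completely rational. By Th. 2.1 so is their coset, which by (B) is the net of the commutant. Now apply (1). ∎

Let $G$ be a simply connected semisimple compact Lie group of any type, at any positive level $L$. Let $H\subset G$ be a closed connected subgroup. As in [X1], decompose the irreducible level $L$ representations of $LG$ under $LH$:
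$$H^i=\bigoplus_\alpha H_{i,\alpha}\otimes H_\alpha .$$
Let $\pi_{i,\alpha}$ be the representation of the coset net on $H_{i,\alpha}$, and let $d_{i,\alpha}$ be its statistical dimension.

**Theorem 6.2.** *For every such pair $H\subset G_L$:*

1. *the inclusion is cofinite, the coset net is completely rational, and the coset VOA is strongly rational;*
2. *Conj. 1 of [X1] holds: each $\pi_{i,\alpha}$ is a finite sum of irreducibles, and these generate a finite dimensional fusion ring;*
3. *Conj. 2 of [X1] holds:*
$$d_{i,\alpha}=\lim_{\beta\downarrow0}\frac{\operatorname{Tr}_{H_{i,\alpha}}e^{-\beta L_0}}{\operatorname{Tr}_{H_{0,0}}e^{-\beta L_0}}.$$

*Proof.* Ad (1): Loop group nets of simply connected groups, even lattice nets, and their tensor products are completely rational (cf. [T], [Gui]). The group $H$ has a finite cover which is the product of a simply connected semisimple group and a torus. The loops which lift to this cover generate a net of the kind just listed, and they form a normal subgroup of finite index. By (A), the subnet generated by $LH$ is completely rational. Apply Th. 2.1 and Th. 6.1(1).

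Ad (2): Formula (3.1) of [X1] reads $\sum_\alpha d_{i,\alpha}d_\alpha=d_i\,d(G/H)^2$, where $d(G/H)^2$ is the index in Th. 2.1(2). The right side is finite, so each $\pi_{i,\alpha}$ has finite index. The rest follows from (A).

Ad (3): By Th. 2.1(1), $\pi_{0,0}$ is the vacuum representation. On a finite index representation the Möbius action implementing covariance is unique (cf. Prop. 2.2 of [GL]). So the coset operator $L_0$ is the one in Th. 6.1(2), and that theorem applies. ∎

As observed in 2.3 of [X1], part (3) implies the positivity conjecture of Kac and Wakimoto (Conj. 2.5 of [KW]). The proof works equally well with $H$ replaced by a finite cover.

### 6.2 More examples

For every simple $\mathfrak g$ and all positive integers $k,l$, the commutant of $L_{k+l}(\mathfrak g)$ in $L_k(\mathfrak g)\otimes L_l(\mathfrak g)$ is strongly rational. No branching rules were used above, so Th. 6.2 also covers all the Maverick cosets discussed in 4.4 of [X1].

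Let $W$ be a unitary subalgebra of a strongly rational unitary VOA $V$, with $\mathcal A_W\subset\mathcal A_V$ of finite index. By (A) and Th. 6.1(1), $W$ is strongly rational. This includes the generalized orbifolds of [Bi], which need not come from a group.
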